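# Fast Classical Simulation of Quantum Circuits of Subquadratic Size

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a randomized classical algorithm that simulates any $n$-qubit circuit with $t\ge n$ gates in time $2^{n-\Omega(n^2/t)}$, up to polynomial factors. It estimates every output amplitude, and the joint distribution of any half of the output qubits, to exponentially small additive error. The algorithm maintains a sparse, unbiased estimate of the state, whose error is large in norm but small in every fixed direction. It beats state-vector simulation superpolynomially for all $t=o(n^2/\log n)$, with no assumption on geometry or entanglement, and even if $t$ counts only the non-Clifford gates, or only the non-diagonal gates. With black-box diagonal gates, the saving $n^2/t$ is optimal up to a constant factor. For $k$-fold Forrelation we obtain the exact exponent: the problem can be solved in *time* $2^{n(1-1/k)}\mathrm{poly}(n,k)$, which matches the known query lower bound.

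## 1 Introduction

Classical simulation of quantum circuits is used to test hardware, to study many-body dynamics, and to set the baseline for claims of quantum advantage. We consider the basic *additive-error simulation* problem. Given gates $U_1,\dots,U_t$ on $n$ qubits, we want to approximate the amplitudes and measurement statistics of

$$\psi:=U_t\cdots U_1e_0\in\mathbb C^{2^n},\tag{1}$$

where $e_z$ is the basis vector indexed by $z\in\mathbb F_2^n$.

The natural parameters are the width $n$ and the size $t$. The state-vector method takes time $O(t2^n)$. The other general methods take time exponential, or nearly exponential, in $t$ (see Section 1.2). To our knowledge, *no algorithm was known to save a superpolynomial factor over $2^n$ for circuits with $n^{1+\gamma}$ gates*, for any $\gamma>0$, even with constant error.

### 1.1 Our Results

We obtain such a saving for every $\gamma<1$. Our algorithm splits the circuit into blocks of $\Theta(n)$ gates and alternates between two operations:

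- **Sampling.** Each block determines a partition of $\mathbb F_2^n$ into cosets whose amplitudes it does not mix. We draw a small fraction of these cosets in proportion to their squared norm, and reweight them.
- **Propagation.** We apply the whole block exactly to each sampled coset. This does not increase the number of stored amplitudes.

**Theorem 1** (informal; see Sections 2.3 and 3). *For any circuit with $t\ge n$ one- and two-qubit gates, we can compute all amplitudes of $\psi$ to within $2^{-n/10}$, and the distribution of any $n/2$ output qubits to within total variation distance $2^{-n/10}$. The time is $2^{n-\Omega(n^2/t)}$ times a polynomial in the input size. The same holds if $t$ counts only the non-Clifford gates, or only the non-diagonal gates.*

In particular, circuits of depth $d$ take time $2^{n-\Omega(n/d)}$. Evolution for constant time under any Hamiltonian whose Pauli coefficients have total magnitude $O(n)$ takes time $2^{(1-\Omega(1))n}$.

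When the gates come in full Hadamard layers, a second algorithm does better.

**Theorem 2** (informal; see Section 4.2). *The $k$-fold Forrelation of $n$-bit functions can be estimated to within $\epsilon$ in time $\epsilon^{-2/k}2^{n(1-1/k)}\mathrm{poly}(n,k)$.*

This matches the query lower bound of Bansal and Sinha [5]. Their bound also locates the limit of Theorem 1.

**Theorem 3** (informal; see Section 4.3). *For circuits with $t$ Hadamard gates and black-box diagonal gates, where $n\ll t\ll n^2/\log n$, the optimal time for estimating an amplitude to within $2^{-6t/n}$ is $2^{n-\Theta(n^2/t)}$. The hidden constant lies between $1/4-o(1)$ and $1+o(1)$.*

All our guarantees are additive. We do not compute exact amplitudes or sample all $n$ output qubits, and we leave the factor of four in Theorem 3 open.

### 1.2 Existing Approaches for Circuit Simulation

Tensor-network contraction is exponential in the treewidth of the circuit [14], which can be $\Omega(n)$ already at linear size. Stabilizer decompositions simulate $t$ $T$-gates in time about $2^{0.23t}$ approximately [6, 7] and $2^{0.39t}$ exactly [20]. These bounds exceed $2^n$ once $t\ge5n$. Aaronson and Chen [2] reduce the memory below $2^n$, at the price of more time. At constant depth, individual output probabilities can be estimated in polynomial time [9].

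Subexponential algorithms for satisfiability and counting have recently been announced [3, 17], and [15] discusses their consequences for quantum circuits. For circuits of linear size, that route gives a better bound than Theorem 1. However, the reported exponents do not save a fixed power of the instance size, so they do not reach $t=n^{1+\gamma}$.

Randomly sparsifying the iterates of a matrix recursion is an established numerical technique [13], and truncated state vectors are used in practical simulators [16]. We know of no worst-case bound for these methods that improves on $2^n$ in our range of $t$.

The closest work is that of Bravyi, Gosset, Grier and Schaeffer [8]. They estimate $k$-fold Forrelation [1] with $O(k\epsilon^{-2/k}2^{n(1-1/k)})$ *queries*, by repeatedly sampling orthogonal components of the state according to their squared norm. Our Lemmas 1 and 2 adapt their estimator. Their algorithm multiplies full state vectors between queries, so it saves no time. They obtain a matching running time for $k=2$, using random affine subspaces. The new step in Theorem 1 is to choose components on which a long run of gates can be applied without ever forming the full vector. Theorem 2 combines their affine subspaces with the Goldreich–Levin algorithm [10, 12]. It also uses a technique of Banerjee and Lofgren [4] for Markov chains: write a vector as a sparse estimate plus an entrywise small residual, and sample only the residual.

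## 2 The Coset-Sampling Algorithm

### 2.1 Algorithm

Logarithms are base 2, $\|\cdot\|$ is the Euclidean norm, and $\operatorname{Var}X=\mathbb E|X-\mathbb EX|^2$. We count operations on complex numbers and $n$-bit words, and random draws, at unit cost. Sparse vectors are stored in search trees, with $O(n)$ time per access. We write $x_C$ for the vector that agrees with $x$ on $C$ and vanishes elsewhere.

A **flip gate** is a unitary of the form

$$Ge_z=\alpha(z)\,e_{z+s}+\beta(z)\,e_{z+s+v},$$

where the shift $s$ and the *flip vector* $v$ are given elements of $\mathbb F_2^n$. We charge unit cost for evaluating $\alpha$ and $\beta$; a polynomial cost multiplies our bounds by that polynomial. One-qubit gates, Toffoli gates and Pauli rotations $e^{i\theta P}$ are flip gates. The product of a flip gate with a diagonal unitary or a Pauli operator is again a flip gate.

For Hamiltonian dynamics we need slightly more generality. A **program** is a sequence of unitaries $U_1,\dots,U_t$ with $U_j=a_j\,\mathbb E[G_j]$, where $a_j\ge1$ is known and $G_j$ is a random flip gate that we can draw. Its *weight* is $A=\prod_ja_j$. A circuit of flip gates is a program of weight 1.

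> **Algorithm 1: COSET-STEP**$(x,\text{block},M)$
>
> *Input:* a sparse vector $x$, and a block of at most $b$ consecutive steps, with weight $a$.
>
> 1. Set $y=0$. If $x=0$, return $y$.
> 2. Repeat $M$ times independently:
>    - Draw the gates of the block independently, and let $W$ be their product.
>    - Choose a subspace $V$ of dimension $b$ that contains their flip vectors.
>    - Draw $z$ with probability $|x(z)|^2/\|x\|^2$, and let $C=z+V$.
>    - Add $\xi/M$ to $y$, where $\xi=a\,\dfrac{\|x\|^2}{\|x_C\|^2}\,Wx_C$.
> 3. Return $y$.

> **Algorithm 2: COSET-SIM**$(b,r)$
>
> *Input:* a program with $t\ge n$ steps, and integers $b\ge1$, $r\ge0$ with $b+r\le n$.
>
> 1. Split the program into $k=\lceil t/b\rceil$ blocks of at most $b$ steps.
> 2. Set $x_0=e_0$ and $M=2^{n-b-r}$.
> 3. For $j=1,\dots,k$, set $x_j=\text{COSET-STEP}(x_{j-1},\text{block }j,M)$.
> 4. Return $x_k$.

### 2.2 Intuition Behind the Algorithm

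Each sampling step keeps about a $2^{-r}$ fraction of the cosets, and can inflate the squared norm by about $2^r$. After $k$ blocks, the vector may therefore consist almost entirely of noise, with squared norm $2^{rk}$. But the noise has mean zero and is spread over $2^{n-b}$ orthogonal subspaces. Its variance in any fixed direction is only about $2^{rk}/2^{n-b}$, and later gates cannot increase this bound because they are unitary.

So we can afford $rk\approx n-b$. We pay for sampling once per block, so $k\approx t/b$, and the saving is $r\approx b(n-b)/t$. At $b=n/2$ this is $n^2/4t$.

### 2.3 Performance Analysis

We begin with a single block.

**Lemma 1.** *Let $U$ be the unitary of the block, and let $y$ be the output of COSET-STEP with $M=2^{n-b-r}$. For every vector $w$,*

$$\mathbb Ey=Ux,\qquad \mathbb E\|y\|^2\le(1+2^ra^2)\|x\|^2,\qquad \operatorname{Var}\langle w,y\rangle\le\frac{a^2\|x\|^2\|w\|^2}{M}.$$

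*Proof.* Assume $x\neq0$, and condition on $W$ and $V$ in one repetition. A coset $C$ is drawn with probability $\|x_C\|^2/\|x\|^2$. Summing over the at most $2^{n-b}$ cosets with $x_C\ne0$ gives

$$\mathbb E\xi=a\sum_CWx_C=aWx,\qquad \mathbb E\|\xi\|^2=a^2\|x\|^2\sum_C1\le2^{n-b}a^2\|x\|^2.$$

Applying Cauchy–Schwarz within each coset gives

$$\mathbb E|\langle w,\xi\rangle|^2=a^2\|x\|^2\sum_C\frac{|\langle W^*w,x_C\rangle|^2}{\|x_C\|^2}\le a^2\|x\|^2\sum_C\|(W^*w)_C\|^2\le a^2\|x\|^2\|w\|^2.$$

Now remove the conditioning. The gates are independent, so $a\,\mathbb EW=U$. The vector $y$ is the mean of $M$ independent copies of $\xi$, and $\|Ux\|=\|x\|$. The three claims follow. ∎

The next lemma is the invariant on which the simulation rests.

**Lemma 2.** *Let $\Gamma=A^2(1+2^r)^k$ and $\sigma^2=\Gamma\,2^{b-n}$. COSET-SIM runs in time $O(nt\,2^{n-r})$. Its output $x$ has at most $2^{n-r}$ nonzero entries and satisfies*

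$$\mathbb Ex=\psi,\qquad\mathbb E\|x\|^2\le\Gamma,\qquad\operatorname{Var}\langle w,x\rangle\le\sigma^2\|w\|^2\quad\text{for all }w.$$

*Proof.* Let block $j$ have unitary $B_j$ and weight $A_j$, and put $\gamma_j=\prod_{i\le j}(1+2^rA_i^2)$. By Lemma 1 and induction, $\mathbb E\|x_j\|^2\le\gamma_j\le\Gamma$.

Let $w_j=(B_k\cdots B_{j+1})^*w$, so that $\|w_j\|=\|w\|$. Since $\langle w_j,B_jx_{j-1}\rangle=\langle w_{j-1},x_{j-1}\rangle$,

$$\langle w,x_k\rangle-\langle w,\psi\rangle=\sum_{j=1}^k\langle w_j,\,x_j-B_jx_{j-1}\rangle.\tag{2}$$

Each term has mean zero given the earlier blocks. Hence $x_k$ is unbiased and the terms are uncorrelated. Lemma 1 then gives

$$\frac{\operatorname{Var}\langle w,x_k\rangle}{\|w\|^2}\le\sum_j\frac{A_j^2\gamma_{j-1}}M=2^{b-n}\sum_j(\gamma_j-\gamma_{j-1})\le\sigma^2.$$

For the running time, observe that a flip gate with $v\in V$ maps vectors supported on a coset $C$ of $V$ to vectors supported on $C+s$. So every intermediate vector in the computation of $Wx_C$ has at most $2^b$ nonzero entries, and each gate costs $O(n2^b)$. Finding $V$ by Gaussian elimination, drawing $z$ from a table of prefix sums, and reading $x_C$ cost $O(bn2^b)$ together. A block therefore takes time $O(Mbn2^b)$ and produces at most $M2^b=2^{n-r}$ entries. Finally, $kb\le2t$. ∎

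We can now state the guarantee in full.

**Theorem 1.** *Consider a program with $t\ge n$ steps and weight $A$. Let $0<\epsilon<1$, let $m\ge0$ be an integer, and suppose that*

$$\lambda:=n-m-2\log(A^2/\epsilon)-8\ \ge\ \sqrt{20t}.$$

*Each of the following can be computed, with probability at least $3/4$, in time $O(n^2t\,2^{n-\lambda^2/(20t)})$:*

*(a) a sparse vector $\widehat\psi$ with $\|\widehat\psi-\psi\|_\infty\le\epsilon$;*

*(b) the value $\langle\psi,O\psi\rangle$ to within $\epsilon$, for a given Pauli or diagonal Hermitian operator $O$ of norm at most 1;*

*(c) the law of $f(z)$ to within total variation distance $\epsilon$, where $z$ has probability $|\psi(z)|^2$ and $f:\mathbb F_2^n\to\{0,1\}^m$ is given as a black box.*

*Proof.* Take $b=\lfloor\lambda/2\rfloor$ and $r=\lfloor\lambda/(4k)\rfloor-1$. Since $b\ge\lambda/4$ and $\lambda\le n\le t$, we have $k\le5t/\lambda$. Hence $r\ge0$, $r\ge\lambda^2/(20t)-2$, and $b+r\le n$. Also $\Gamma\le A^22^{(r+1)k}\le A^22^{\lambda/4}$, so

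$$2^m\sigma^2\Gamma\le A^42^{m+\lambda-n}=\epsilon^2/256.\tag{3}$$

(a) Run COSET-SIM $R=2n+1$ times, and take coordinatewise medians of the real and imaginary parts. Only coordinates in the union of the supports need to be examined. Since $\sigma^2\le\epsilon^2/256$, a given real or imaginary part errs by more than $\epsilon/2$ in one run with probability at most $1/64$. Its median does so with probability at most $2^R64^{-R/2}=4^{-R}$. A union bound over the $2^{n+1}$ parts proves the claim. The runs cost $O(n^2t\,2^{n-r})$, which dominates the $O(n^32^{n-r})$ cost of the medians.

(b) Let $x,x'$ be independent outputs. For any Hermitian $O$,

$$\langle x',Ox\rangle-\langle\psi,O\psi\rangle=\langle x'-\psi,Ox\rangle+\langle O\psi,x-\psi\rangle.$$

The first term has mean zero given $x$, so the two terms are uncorrelated. By Lemma 2 and Jensen's inequality,

$$\mathbb E|\langle x',Ox\rangle-\langle\psi,O\psi\rangle|^2\le\sigma^2\,\mathbb E\|Ox\|^2+\sigma^2\|O\psi\|^2\le2\sigma^2\,\mathbb E\|Ox\|^2.\tag{4}$$

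If $\|O\|\le1$, this is at most $\epsilon^2/128$ by (3), and Chebyshev's inequality applies. One pass over the support of $x$ computes $\langle x',Ox\rangle$.

(c) Let $\Pi_c$ project onto the strings with $f(z)=c$. Put $p(c)=\langle\psi,\Pi_c\psi\rangle$ and $\widehat p(c)=\operatorname{Re}\langle x',\Pi_cx\rangle$. One pass computes all the nonzero values of $\widehat p$. By (4), Cauchy–Schwarz and (3),

$$\mathbb E\|\widehat p-p\|_1\le\sum_c\sigma\sqrt{2\,\mathbb E\|\Pi_cx\|^2}\le\sigma\sqrt{2^{m+1}\Gamma}\le\epsilon/8.$$

So $\|\widehat p-p\|_1\le\epsilon/2$ with probability at least $3/4$. Replacing negative values by zero does not increase this error, and normalizing at most doubles it. ∎

## 3 Applications of Coset Sampling

We suppress factors polynomial in the input size. Unless stated otherwise, we take $m\le n/2$ and $\epsilon\ge2^{-n/10}$, so that $\lambda=\Omega(n)$ when $A=1$. Whenever the hypothesis $\lambda\ge\sqrt{20t}$ fails, the state-vector method already meets the bounds below.

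- **General circuits.** Up to a phase, every two-qubit gate is a product of four one-qubit gates and three Pauli rotations [11]. So $t\ge n$ arbitrary gates become at most $7t$ flip gates, and the time is $2^{n-\Omega(n^2/t)}$. For depth $d$ and any connectivity, this is $2^{n-\Omega(n/d)}$.

- **Free diagonal gates.** Diagonal gates with efficiently computable entries are absorbed into neighboring flip gates, so only the other gates count toward $t$. For example, $p$ rounds of QAOA with any efficiently computable cost function need $(p+1)n$ flip gates, and take time $2^{n-\Omega(n/p)}$.

- **Free Clifford gates.** Suppose there are $t\ge n$ non-Clifford gates on at most two qubits each, and any number of Clifford gates. Write each non-Clifford gate as a phase times at most 15 Pauli rotations. Move every Clifford gate $C$ to the start of the circuit, using $Ce^{i\theta P}=e^{i\theta CPC^*}C$. This leaves at most $15t$ Pauli rotations acting on a stabilizer state
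$$2^{-d/2}\sum_{z\in z_0+V}\omega(z)e_z,$$
where $d=\dim V$ and $|\omega(z)|=1$. The data $z_0$, $V$ and $\omega$, including the global phase, are computable in polynomial time [6, 18].

  Let $v_1,\dots,v_d$ be a reduced echelon basis of $V$, with pivots $p_1,\dots,p_d$. The flip gates $(I+X^{v_i}Z_{p_i})/\sqrt2$, applied in turn, take $e_0$ to the uniform superposition on $V$. The shift $z_0$ and the phases $\omega$ are absorbed into the next gate. We obtain at most $15t+n$ flip gates, so the time is again $2^{n-\Omega(n^2/t)}$. This completes the proof of the informal Theorem 1.

- **Sampling most of the qubits.** For constant $\epsilon$, part (c) with $m=n-g$ samples all but $g$ of the output qubits in time $2^{n-\Omega(g^2/t)}$. With black-box diagonal gates, some qubits must be left out: approximate Fourier sampling uses only $2n$ Hadamard gates, yet requires $\Omega(2^n)$ classical queries [2].

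- **Hamiltonian dynamics.** Let $\mathcal H=\sum_jh_jP_j$, where $h_j>0$ and the $P_j$ are signed Pauli operators of any locality. Let $\psi=e^{-i\tau\mathcal H}e_0$ and $L=\tau\sum_jh_j$. We claim that tasks (a)–(c) take expected time
$$\mathrm{poly}(L)\cdot2^{\,n-\Omega(\min\{n,\ n^3/L^2\})}.$$

  We use the decomposition of Wan, Berta and Campbell [19]. Put $\overline{\mathcal H}=\mathcal H/\sum_jh_j$, $t=\max\{n,\lceil32L^2/n\rceil\}$, $\theta=L/t\le1$, and $\theta_\ell=\theta/(\ell+1)$. Pairing the terms of the Taylor series gives
$$e^{-i\theta\overline{\mathcal H}}=\sum_{\ell\text{ even}}\frac{(-i\theta)^\ell}{\ell!}\,\overline{\mathcal H}^{\,\ell}\,\bigl(I-i\theta_\ell\overline{\mathcal H}\bigr).$$
Draw an even $\ell$ with probability $\theta^\ell/(\ell!\cosh\theta)$, so that $\mathbb E\ell\le1$. Draw terms $P^{(0)},\dots,P^{(\ell)}$ independently, with probabilities proportional to the $h_j$. Let
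$$G=\pm(-i)^\ell P^{(1)}\cdots P^{(\ell)}\,\frac{I-i\theta_\ell P^{(0)}}{\sqrt{1+\theta_\ell^2}},$$
where the sign is random with mean $\sqrt{(1+\theta_\ell^2)/(1+\theta^2)}$. Then $G$ is a flip gate, and $e^{-i\theta\overline{\mathcal H}}=a\,\mathbb EG$ with $a=\sqrt{1+\theta^2}\cosh\theta\le e^{\theta^2}$. The resulting program of $t$ steps has weight $A\le e^{L^2/t}\le e^{n/32}$. Hence $\lambda\ge n/10-8$, and Theorem 1 proves the claim.

## 4 Forrelation and Optimality

In this section vectors are real, $N=2^n$, and $H$ is the normalized $N\times N$ Walsh–Hadamard matrix. Given black-box functions $f_1,\dots,f_k:\mathbb F_2^n\to\{\pm1\}$, put $D_j=\operatorname{diag}(f_j)$. Their *$k$-fold Forrelation* is

$$\Phi=\langle e_0,\;HD_kH\cdots D_1H\,e_0\rangle.$$

Coset sampling saves about $n/(4k)$ in the exponent here. To save $n/k$, we must pass through a whole Hadamard layer with one sampling step, and spread the noise over nearly all $N$ directions.

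### 4.1 Algorithm

Fix $Q=2^q\le N$, and let $K=N/Q$. For $a\in\mathbb F_2^n$ and $B\in\mathbb F_2^{n\times q}$, define the *folding* of $x$ by

$$F_{a,B}\,x(j)=\sum_{z:\,B^Tz=j}(-1)^{a\cdot z}x(z),\qquad j\in\mathbb F_2^q.$$

Expanding the definition of $H$ shows that

$$(Hx)(a+Bu)=N^{-1/2}\sum_j(-1)^{u\cdot j}F_{a,B}\,x(j),\qquad u\in\mathbb F_2^q.\tag{5}$$

Let $x$ be sparse and $v=Hx$. With a fast Walsh–Hadamard transform of length $Q$, identity (5) gives us two operations:

- We can evaluate $v$ at all the points $a+Bu$ in time $O(n(|\operatorname{supp}x|+Q))$.
- Since $Hv=x$, we can invert (5) and obtain the table $F_{a,B}\,v$ from $Q$ entries of $x$, in time $O(nQ)$.

> **Algorithm 3: SPARSE-HADAMARD**$(x)$
>
> 1. If $x=0$, return 0. Otherwise compute the sparse estimate $h$ of Lemma 3, and let $\rho=Hx-h$ denote the residual.
> 2. Draw $a$ and $B$ uniformly, and evaluate $\rho$ at the points $a+Bu$.
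> 3. Return $y=h+K\sum_{u\in\mathbb F_2^q}\rho(a+Bu)\,e_{a+Bu}$.

To estimate $\Phi$, set $x_0=e_0$. For $j=1,\dots,k$, compute $y_j=\text{SPARSE-HADAMARD}(x_{j-1})$ and $x_j=D_jy_j$. Output $\widehat\Phi=N^{-1/2}\sum_zx_k(z)$.

### 4.2 Performance Analysis

The first lemma is a form of the Goldreich–Levin algorithm [10, 12]. We prove it because we need its guarantees in expectation.

**Lemma 3.** *In time $O(n^3Q+n|\operatorname{supp}x|)$ we can compute a random vector $h$, with at most $(4n+7)Q$ nonzero entries, such that $\rho=Hx-h$ satisfies*

$$\mathbb E\|\rho\|_\infty^2\le73n\|x\|^2/Q,\qquad\mathbb E\|\rho\|^2\le2\|x\|^2.$$

*Proof.* Scale so that $\|x\|=1$. Put $v=Hx$, $\eta=2\sqrt{(n+1)/Q}$ and $R=4n+7$. For uniform $a$ and $B$, define

$$Y_{a,B}(z)=(-1)^{a\cdot z}F_{a,B}\,v(B^Tz).$$

Averaging over $a$ removes all cross terms, so

$$\mathbb E\bigl(Y_{a,B}(z)-v(z)\bigr)^2=\sum_{z'\ne z}v(z')^2\Pr[B^Tz'=B^Tz]\le1/Q.$$

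Thus $|Y_{a,B}(z)-v(z)|\ge\eta$ with probability at most $1/(4(n+1))$.

*Finding candidates.* Repeat the following $R$ times. Draw $a$ and $B$, and let $a_i$ be $a$ with its $i$th bit flipped. Compute the tables $F_{a,B}\,v$ and $F_{a_i,B}\,v$ for all $i$. For each $j\in\mathbb F_2^q$, list the string whose $i$th bit is 1 exactly when $F_{a,B}\,v(j)$ and $F_{a_i,B}\,v(j)$ have opposite signs.

Suppose $|v(z)|\ge\eta$. In one round, with probability at least $3/4$, all $n+1$ values $Y_{a,B}(z),Y_{a_1,B}(z),\dots,Y_{a_n,B}(z)$ have the sign of $v(z)$. In that case the string listed for $j=B^Tz$ is $z$. So $z$ is missed in every round with probability at most $4^{-R}$.

*Estimating values.* Draw $R$ fresh pairs $(a,B)$. For each listed $z$, let $\mu(z)$ be the median of the $R$ values $Y_{a,B}(z)$, clipped to $[-1,1]$. Then $|\mu(z)-v(z)|\ge\eta$ with probability at most $2^R8^{-R/2}=2^{-R/2}$. Set $h(z)=\mu(z)$ if $z$ is listed and $|\mu(z)|>2\eta$, and set $h(z)=0$ otherwise.

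*Bounding the residual.* The probability that either failure occurs for some $z$ is at most $N(4^{-R}+2^{-R/2})\le1/(4N)$. Suppose there is no failure. If $h(z)\ne0$, then $|\rho(z)|<\eta<|v(z)|$. If $h(z)=0$, then $|\rho(z)|=|v(z)|\le3\eta$. Hence $\|\rho\|\le1$ and $\|\rho\|_\infty^2\le9\eta^2\le72n/Q$. If there is a failure, we still have $\|\rho\|_\infty\le2$ and $\|\rho\|^2\le4N$. Taking expectations gives both bounds.

We compute $O(n^2)$ tables at cost $O(nQ)$ each, and $O(n^2Q)$ values of $Y$ at cost $O(n)$ each. This gives the running time. ∎

**Lemma 4.** *The output $y$ of SPARSE-HADAMARD has $O(nQ)$ nonzero entries, and satisfies $\mathbb Ey=Hx$ and $\mathbb E\|y\|^2\le3K\|x\|^2$. For every unit vector $w$,*

$$\operatorname{Var}\langle w,y\rangle\le73nK^2\|x\|^2/N.$$

*If every entry of $w$ is $\pm N^{-1/2}$, then $\operatorname{Var}\langle w,y\rangle\le2K\|x\|^2/N$.*

*Proof.* Condition on $h$. The $Q$ points $a+Bu$ are uniform and pairwise independent. Therefore

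$$\mathbb E[y\mid h]=h+\rho=Hx,\qquad\operatorname{Var}\bigl(\langle w,y\rangle\mid h\bigr)\le K\sum_zw(z)^2\rho(z)^2.$$

The conditional mean does not depend on $h$, so the variance is the expectation of the conditional variance. The last sum is at most $\|w\|^2\|\rho\|_\infty^2$, and also at most $\|w\|_\infty^2\|\rho\|^2$. Lemma 3 now gives the two variance bounds. Summing over $w=e_z$ gives $\mathbb E\|y\|^2\le\|x\|^2+K\,\mathbb E\|\rho\|^2\le3K\|x\|^2$. ∎

**Theorem 2.** *For $k\ge2$ and $0<\epsilon<1$, the value $\Phi$ can be estimated to within $\epsilon$, with probability at least $3/4$, in time $O(kn^4\epsilon^{-2/k}N^{1-1/k})$.*

*Proof.* Define unit vectors $w_k=D_kHe_0$ and $w_j=D_jHw_{j+1}$ for $j<k$. As in (2),

$$\widehat\Phi-\Phi=\sum_{j=1}^k\langle w_j,\;y_j-Hx_{j-1}\rangle,$$

and each term has mean zero given the earlier layers. By Lemma 4, $\mathbb E\|x_j\|^2\le(3K)^j$. Every entry of $w_k$ is $\pm N^{-1/2}$, so the stronger variance bound applies to the last term. Hence

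$$\mathbb E(\widehat\Phi-\Phi)^2\le\frac{73nK^2}N\sum_{j=1}^{k-1}(3K)^{j-1}+\frac{2K}N(3K)^{k-1}\le\frac{13n(3K)^k}N.$$

Let $\kappa=\frac13\bigl(\epsilon^2N/(52n)\bigr)^{1/k}$. If $\kappa\ge1$, take $K$ to be the largest power of two that is at most $\kappa$. The mean squared error is then at most $\epsilon^2/4$, so Chebyshev's inequality gives the success probability. The time is $O(kn^3Q)=O(kn^3N/\kappa)$. If $\kappa<1$, compute $\Phi$ exactly in time $O(knN)\le O(knN/\kappa)$. In both cases, $N/\kappa=O(n\,\epsilon^{-2/k}N^{1-1/k})$ gives the stated bound. ∎

### 4.3 Lower Bounds

We use the following result of Bansal and Sinha [5, Corollary 1.4]. Let $k\ge2$ and $\delta=2^{-5k}$. Any randomized algorithm that distinguishes $\Phi\ge\delta$ from $|\Phi|\le\delta/2$, with error probability at most $1/3$, makes

$$\Omega\!\left(k^{-29}\bigl(N/\log(kN)\bigr)^{1-1/k}\right)\tag{6}$$

queries. Theorem 2 with $\epsilon=\delta/5$ solves this problem in time $O(kn^4N^{1-1/k})$. Its time complexity is therefore $N^{1-1/k}$, up to factors polynomial in $n$ and $k$.

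The same lower bound shows that coset sampling has the right dependence on $t$.

**Theorem 3.** *Let $t=t(n)$ satisfy $t=\omega(n)$ and $t=o(n^2/\log n)$, and let $\epsilon=2^{-6t/n}$. Consider circuits of at most $t$ Hadamard gates, with a black-box diagonal $\pm1$ gate in each gap between them. Let $T$ be the optimal worst-case time for estimating $\psi(0)$ to within $\epsilon$, with probability at least $3/4$. Then*

$$\left(\tfrac14-o(1)\right)\frac{n^2}t\ \le\ n-\log T\ \le\ (1+o(1))\frac{n^2}t.$$

*Proof.* By assumption, $\log n=o(n^2/t)$ and $\log(1/\epsilon)=o(n)$.

For the left inequality, absorb the diagonal gates and pad with identities to get $t$ flip gates. Run COSET-SIM with $b=\lfloor n/2\rfloor$, so that $k=(2+o(1))t/n$, and with

$$r=\left\lfloor\frac{n/2-2\log(1/\epsilon)-2}{k}\right\rfloor-1=\left(\tfrac14-o(1)\right)\frac{n^2}t.$$

Lemma 2 gives $\sigma^2\le2^{(r+1)k-n/2}\le\epsilon^2/4$. So the entry $x(0)$ is a valid estimate, and it is computed in time $2^{n-r+O(\log n)}$.

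For the right inequality, let $k=\lfloor t/n\rfloor-1$. The $k$-fold Forrelation is the amplitude $\psi(0)$ of a circuit with $(k+1)n\le t$ Hadamard gates. Since $\epsilon<2^{-5k}/4$, estimating this amplitude solves the problem in (6). Thus $\log T\ge n-n/k-O(\log n)$, and $n/k=(1+o(1))n^2/t$. ∎
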